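\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[a4paper,textwidth=15cm,textheight=24cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{qst*}{Question}
\newtheorem*{thmA}{Theorem \ref{thm_main}}
\newtheorem*{thmB}{Theorem \ref{thm_prim}}

\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\m}{^{-1}}
\renewcommand{\phi}{\varphi}

\title{Laws of symmetric groups have superlinear length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every non-trivial law of the symmetric group $\Sym(n)$ has length at least $c\,n\log n$.
Equivalently, every non-trivial element of length $L$ of a free group lies outside some subgroup of index $O(L/\log L)$.
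To our knowledge, the bounds known before were linear.

We also show that an element of length $L$ which is not a proper power belongs to a basis of a subgroup of index $O(L/\log L)$.
All constants are independent of the rank of the free group.
\end{abstract}

Take a reduced word $w$ in some letters and their inverses. Substitute a permutation of $n$ points for each letter, and multiply.
If the outcome is the identity whatever the permutations, then $w$ is a \emph{law} of $\Sym(n)$.
Let $\alpha(n)$ be the length of the shortest non-trivial law of $\Sym(n)$ in two letters.

Laws measure how efficiently a free group $F$ is residually finite.
For $w\in F\setminus\{1\}$, let $D(w)$ be the least index of a subgroup of $F$ that does not contain $w$.
Then $w$ is a law of $\Sym(n)$ if and only if $D(w)>n$.
Writing $w$ along a segment shows that $D(w)\leq |w|+1$, and so $\alpha(n)\geq n$.

Bou-Rabee and McReynolds \cite{BRM} showed that $D(w)$ can be much larger than $\log|w|$, which answered a question of Bogopolski.
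Kozma and Thom \cite{KT} went on to prove that $\alpha(n)\leq \exp(C\log^4 n\log\log n)$.
In the other direction, Buskin \cite{Buskin} obtained $D(w)\leq |w|/2+2$, hence $\alpha(n)\geq 2n-O(1)$.
A recent note of Beker, Mili\'cevi\'c and Mrazovi\'c \cite{BMM} improves the lower bound on $\alpha(n)$ with the help of a computer verification.
Kozma and Thom single out the growth of $D$ as an open problem, and observe that the linear upper bound has resisted substantial improvement.
As far as we know, the following question has remained open.

\begin{qst*}
Does $\alpha(n)/n$ tend to infinity? Equivalently, is $D(w)=o(|w|)$?
\end{qst*}

We answer it positively.

\begin{thmA}
There are absolute constants $C,c>0$ such that every element $w$ of length $L\geq 2$ of a finitely generated free group satisfies
$$D(w)\leq C\,\frac{L}{\log L}.$$
Every non-trivial law of $\Sym(n)$, in any number of letters, has length at least $c\,n\log n$.
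\end{thmA}

By the pigeonhole principle, any given pair of elements of $\Sym(n)$ satisfies a relation of length $O(n\log n)$.
Thus no argument that tests all words on a single pair of permutations could give a better order of growth.
We do not claim that $n\log n$ is the true order of $\alpha(n)$.

Our second result concerns the \emph{primitivity index} of Gupta and Kapovich \cite{GK}.
This is the least index of a subgroup in which $w$ is primitive, that is, belongs to a basis.
The general upper bound in \cite{GK} is linear in $|w|$. This cannot be improved for the powers of a letter, but proper powers are the only obstruction.

\begin{thmB}
There is an absolute constant $C$ such that every element of length $L\geq 2$ of a finitely generated free group which is not a proper power is primitive in a subgroup of index at most $CL/\log L$.
\end{thmB}

The use of permutations with few cuts is suggested by the work of Dahmani, Fujiwara and Guirardel on interval exchange transformations \cite{DFG}.
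To find a relation between two generic interval exchanges, they compare them with a finite model.
A word can be evaluated in the model along any trajectory that stays away from a sparse set of discontinuities, and a suitable element displaces this set off itself \cite[\S5]{DFG}.
They also modify the domain. They cut it along \emph{boundary connections}, which are pieces of orbit that join two discontinuities without meeting another one, and they realize on circles the transformations whose discontinuities can be removed \cite[\S2]{DFG}.
Our construction resembles this control of discontinuities but has the opposite purpose, namely to prevent a relation. No statement of \cite{DFG} is needed.

Our finite model is a random Schreier graph in which a sparse set of edges has been cut.
We break $w$ into pieces, and displace each piece to a position where it connects two cuts and avoids all the others.
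The pieces may overlap freely, provided that no two of them use the same loose end.
We then reglue the loose ends in the order prescribed by $w$.
The resulting permutations agree with the model away from the cuts, and $w$ moves a point.
A typical vertex can be shared by about $\log L$ pieces, which accounts for the gain.
This procedure fails on long periodic stretches of $w$, and we wind those on circles instead.

Several other ingredients are classical.
We use the folded graphs of Hall and Stallings \cite{Hall,Stallings}, the exposure of random permutations along a path as in \cite{BS}, and the deletion method \cite[Chap.~3]{AS}.
The separate treatment of periodic and aperiodic windows appears in Robson's work on separating words \cite{Robson}.
The logarithmic gain is of the same nature as the one for independent sets in sparse graphs \cite{AKS}.

Section \ref{sec_prelim} introduces models of words and periodic runs.
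Section \ref{sec_circles} winds runs on circles, and Section \ref{sec_cut} places aperiodic pieces along connections.
The two constructions are combined in Section \ref{sec_laws} to bound the length of laws.
Section \ref{sec_prim} deals with primitivity.

\section{Preliminaries}\label{sec_prelim}

\subsection{Folded graphs and models}

Let $F$ be the free group on a finite set $S$. We identify its elements with reduced words.
In all our graphs, the two orientations of an edge carry mutually inverse labels in $S^{\pm1}$.
A graph is \emph{folded} if the oriented edges that start at any given vertex have distinct labels.
A \emph{leaf} is a vertex at which exactly one oriented edge starts.

In a finite folded graph $\Gamma$, each letter defines a partial injection of the vertex set, which extends to a permutation.
So $\Gamma$ is a subgraph of the Schreier graph of a right action of $F$ on the same vertex set.
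The fundamental group of a connected subgraph is a free factor of that of the ambient graph, and we get the following standard facts \cite{Hall,Stallings}.

\begin{lem}\label{lem_hall}
Let $\Gamma$ be a folded graph with $n$ vertices.
\begin{enumerate}
\item If $w$ labels a non-closed path of $\Gamma$, then $w$ acts non-trivially on a set of $n$ points, and $D(w)\leq n$.
\item If $\Gamma$ is connected, then its fundamental group at any vertex is identified by the labels with a free factor of a subgroup of index $n$ of $F$.\qed
\end{enumerate}
\end{lem}

\begin{dfn}
Let $\calU=(u_i)_{i\in I}$ be a finite family of non-empty reduced words, with repetitions allowed.
A \emph{model} of $\calU$ is a folded graph together with a path labelled $u_i$ for each $i\in I$, such that the $2|I|$ endpoints of these paths are pairwise distinct leaves.
We denote by $\sigma(\calU)$ the least number of vertices of a model.
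\end{dfn}

A segment is a model of a single word, so $\sigma(u)\leq |u|+1$.
Taking disjoint unions, we see that $\sigma(\calU\sqcup\calV)\leq\sigma(\calU)+\sigma(\calV)$.

\begin{lem}\label{lem_glue}
If $u=u_1\cdots u_k$ without cancellation, then $\sigma(u)\leq\sigma(u_1,\dots,u_k)$.
\end{lem}

\begin{proof}
In a model of the family, identify the terminal leaf of $u_i$ with the initial leaf of $u_{i+1}$, for each $i<k$.
Two oriented edges start at the resulting vertex. Their labels are the inverse of the last letter of $u_i$ and the first letter of $u_{i+1}$, and these differ.
So the graph is still folded, and it is a model of $u$.
\end{proof}

\subsection{Short axes and runs}

Fix an integer $K\geq 11$. It will be the factor by which we compress words. Set
\begin{equation}\label{eq_const}
Q=4^K,\qquad P=8K^3Q,\qquad \ell=2K^2P,\qquad T=K\ell .
\end{equation}

Let $\calT$ be the Cayley tree of $F$, with an edge labelled $a$ from $g$ to $ga$.
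The group $F$ acts freely on $\calT$ on the left and preserves the labels, so $H\backslash\calT$ is folded for every subgroup $H$.
Each non-trivial element preserves a unique line, its axis, and translates along it.
The stabilizer of an axis is cyclic.

\begin{lem}\label{lem_axes}
If two elements with translation lengths $p,p'$ have distinct axes, then these axes share no segment of length $p+p'$.
\end{lem}

\begin{proof}
Suppose that they share such a segment $[x,y]$. After inverting the elements $g,g'$ if necessary, both translate from $x$ towards $y$.
Then $gg'x=y=g'gx$. So $g$ and $g'$ commute, and they have the same axis.
\end{proof}

Call an axis \emph{short} if it is the axis of an element of translation length at most $P$.
In what follows, $\gamma$ is either a segment of $\calT$, or an axis which is not short.

\begin{dfn}
A \emph{run} of $\gamma$ is a segment of length at least $\ell$ of the form $\gamma\cap A$, where $A$ is a short axis.
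A vertex of $\gamma$ is \emph{aperiodic} if it lies in no run.
\end{dfn}

By Lemma \ref{lem_axes}, $\gamma\cap A$ is always bounded, and a run determines its short axis.
We apply this terminology to a reduced word $u$ by taking $\gamma=[1,u]$.
If a subsegment of $\gamma$ has aperiodic endpoints, then its runs are exactly the runs of $\gamma$ that it contains.

\begin{lem}\label{lem_runs}
Choose either orientation of $\gamma$.
\begin{enumerate}
\item If a run of length $\Lambda$ starts at $s$, and another run starts at $s'\geq s$, then $s'-s\geq\Lambda/2$.
\item If two distinct aperiodic vertices are followed on $\gamma$ by the same word of length $\ell$, then their distance is greater than $P$.
\end{enumerate}
\end{lem}

\begin{proof}
The two runs share no segment of length $2P$, and both have length at least $\ell\geq 4P$.
Hence $s'>s+\Lambda-2P\geq s+\Lambda/2$.

For the second assertion, suppose that the vertices $g$ and $gr$ are followed by the same word of length $\ell$, where $gr$ comes after $g$ and $|r|\leq P$.
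Then the word of length $\ell+|r|$ that follows $g$ is a prefix of $rrr\cdots$, and it begins with $rr$.
So $r$ is cyclically reduced, and this part of $\gamma$ lies on the axis of $grg\m$. This axis is short, so $g$ lies in a run.
\end{proof}

\section{Winding runs on circles}\label{sec_circles}

The goal of this section is to show that the periodic part of a word can be compressed.

\begin{prop}\label{prop_wind}
Let $u$ be a non-empty reduced word whose two endpoints are aperiodic, and let $a$ be its number of aperiodic vertices.
Then $\sigma(u)\leq a+2|u|/K$.
\end{prop}

We first choose the length of the circles, so that a run enters and leaves its circle at distant places.

\begin{lem}\label{lem_length}
For all integers $\Lambda\geq\ell$ and $1\leq p\leq P$, there is a multiple $c$ of $p$ such that $4P<c\leq\Lambda/K$, and such that the distance from $\Lambda$ to $c\bbZ$ is greater than $4P$.
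\end{lem}

\begin{proof}
Let $c$ be the largest multiple of $p$ with $Kc\leq\Lambda-5P$. Then
$$5P\leq \Lambda-Kc<(K+5)P.$$
Since $K\geq 11$, we have $\Lambda\geq 2K^2P\geq (K^2+10K+5)P$.
Thus $c>(\Lambda-5P)/K-P\geq(K+9)P$, and $\Lambda-Kc$ lies strictly between $4P$ and $c-4P$.
\end{proof}

Let $(R_i)$ be the family of runs of $\gamma$, let $A_i$ be the short axis of $R_i$, and let $\Lambda_i$ be the length of $R_i$.
Apply Lemma \ref{lem_length} to $\Lambda_i$ and to the translation length of a generator of the stabilizer of $A_i$. This gives an integer $c_i$.
Let $h_i$ be an element that translates $A_i$ by $c_i$, and let $H$ be the group generated by all the $h_i$.

\begin{lem}\label{lem_pingpong}
The elements $h_i$ form a basis of $H$.
Moreover, if $x$ is an aperiodic vertex of $\gamma$, then $hx\notin\gamma$ for all $h\in H\setminus\{1\}$.
\end{lem}

\begin{proof}
Let $\pi_i:\calT\to A_i$ be the closest point projection.
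Let $J_i$ be the set of points of $A_i$ at distance at most $2P$ from an endpoint of $R_i$, and put $X_i=\pi_i\m(A_i\setminus J_i)$.
We check four properties.

(a) \emph{$\gamma\cap X_i\subset A_i$.}
Indeed, a point of $\gamma\setminus A_i$ projects to an endpoint of $R_i$.

(b) \emph{$A_j\cap X_i=\emptyset$ for $j\neq i$.}
The set $\pi_i(A_j)$ is either a point or $A_i\cap A_j$, so its diameter is less than $2P$.
Since $R_j\not\subset A_i$, it contains an endpoint of $R_i$. Hence $\pi_i(A_j)\subset J_i$.

(c) \emph{$X_i\cap X_j=\emptyset$ for $j\neq i$.}
If $y\in X_i$, then the segment $[y,\pi_i(y)]$ lies in $X_i$, so it misses $A_j$ by (b).
Therefore $\pi_j(y)=\pi_j(\pi_i(y))$, and this point lies in $\pi_j(A_i)\subset J_j$.

(d) \emph{$h_i^q(\calT\setminus X_i)\subset X_i$ for $q\neq0$.}
The distance between two points of $J_i$ is within $4P$ of $0$ or of $\Lambda_i$.
So $h_i^qJ_i\cap J_i=\emptyset$ by the choice of $c_i$. It remains to note that $h_i$ commutes with $\pi_i$.

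Now let $h=h_{i_1}^{q_1}\cdots h_{i_k}^{q_k}$, where $k\geq1$, the exponents are non-zero, and consecutive indices are distinct.
By (c) and (d), $h$ sends any point outside $\bigcup_i X_i$ into $X_{i_1}$.
Such points exist by (b), for instance the points of $J_{i_1}$. So $h\neq1$, which proves the first assertion.

An aperiodic vertex $x$ lies on no $A_i$, and it lies in no $X_i$ by (a).
The point $y=h_{i_2}^{q_2}\cdots h_{i_k}^{q_k}x$ is either $x$ or a point of $X_{i_2}$. In both cases $y\notin A_{i_1}$.
Hence $hx=h_{i_1}^{q_1}y$ lies in $X_{i_1}\setminus A_{i_1}$, and $hx\notin\gamma$ by (a).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_wind}]
Take $\gamma=[1,u]$, and let $\Gamma$ be its image in $H\backslash\calT$. This is a folded graph.
By Lemma \ref{lem_pingpong}, neither endpoint of $\gamma$ is identified with another vertex of $\gamma$.
Their images are therefore distinct leaves, and $\Gamma$ is a model of $u$.

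The image of $R_i$ has at most $c_i\leq\Lambda_i/K$ vertices, and $\sum_i\Lambda_i\leq2|u|$ by Lemma \ref{lem_runs}(1).
So $\Gamma$ has at most $a+2|u|/K$ vertices.
\end{proof}

\section{Connections between cuts}\label{sec_cut}

Let $\calU=(u_i)_{i\in I}$ be a family of reduced words of length greater than $\ell$.
Each member has two \emph{readings}, $u_i$ and $u_i\m$.
For two readings $v,v'$, set
$$\omega(v,v')=\begin{cases}\ell&\text{if $v=v'$ as words,}\\ 1&\text{if $v\neq v'$, but their first $\ell$ letters agree,}\\ 0&\text{otherwise.}\end{cases}$$
Let $\omega(\calU)$ be the sum of $\omega(v,v')$ over the unordered pairs of readings of two different members of $\calU$.
If $|I|=m$, there are at most $2m^2$ such pairs. Passing to a subfamily does not increase $\omega$.

This section is devoted to the following statement.

\begin{prop}\label{prop_pack}
Let $\calU$ be a family of $m$ reduced words whose lengths lie in $(\ell,T]$.
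Assume that $m\geq QT^3$ and $Q\,\omega(\calU)\leq m^2$.

Then $\calU$ has a subfamily $\calV$ with at least $m/100$ members such that $\sigma(\calV)\leq 2m\ell$.
\end{prop}

\subsection{An informal explanation}

Suppose that all the words have length $T=K\ell$, so that separate segments would use about $Km\ell$ vertices.
Take instead a Schreier graph on $N=m\ell$ vertices, and cut each edge with probability $1/\ell$.
This creates about $m$ loose ends for each label, which is the number we need.

A path of length $T$ typically meets $K$ cuts, but it avoids them all with probability about $e^{-K}$.
So if $N$ is much larger than $\ell^2e^K$, each word can be placed in many ways as a path from a cut to a cut that avoids the other cuts.

A given word can only start from a very small proportion of the loose ends.
To use a definite proportion of them, we need different words to be suited to different loose ends.
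This happens when the words diverge within their first $\ell$ letters, and it is the reason for the hypothesis on $\omega(\calU)$.

\subsection{The random construction}

Put $N=m\ell$, $\phi=1/\ell$ and $\lambda=1/40$.
For each letter of $S$, choose independently a uniform random permutation of $V=\{1,\dots,N\}$.
Let $\Sigma$ be the Schreier graph of the resulting right action of $F$ on $V$.

\begin{lem}\label{lem_embed}
Let $Y\subset\calT$ be a subtree that contains $1$ and has $s\leq N/2$ edges, and let $z\in V$.
The map $g\mapsto zg$ is injective on the vertices of $Y$ with probability at least $1-2s^2/N$.
\end{lem}

\begin{proof}
Grow $Y$ from $1$, one edge at a time, and reveal the image of each new edge.
As long as the map is injective, the value of the permutation required at the next step has not been revealed yet.
It is then uniform among at least $N-s\geq N/2$ vertices, of which at most $s$ have been visited.
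So each of the $s$ steps destroys injectivity with probability at most $2s/N$.
\end{proof}

Given $\Sigma$, declare each edge to be \emph{cut} with probability $\phi$, independently.
A \emph{placement} is a pair $(i,x)\in I\times V$. We think of it as the path of $\Sigma$ labelled $u_i$ that starts at $x$.
It is a \emph{connection} if its vertices are distinct, its first and last edges are cut, and none of its other edges is cut.
Given $\Sigma$, a placement $(i,x)$ with distinct vertices is a connection with probability
$$\theta_i=\phi^2(1-\phi)^{|u_i|-2}.$$
Since $(1-\phi)^{-\ell}\leq4$, we have $(1-\phi)^{-T}\leq Q$, and $\theta_i\geq 1/(\ell^2Q)$.

Finally, \emph{mark} each placement $(i,x)$ with probability $\rho_i=\lambda/(N\theta_i)$, independently of each other and of the previous choices.
This makes sense because
$$\rho_i\leq\rho:=\frac{\lambda\ell Q}{m}\leq1 .$$
A marked connection is said to be \emph{retained}.
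Given $\Sigma$, a placement is retained with probability $\lambda/N$ if its vertices are distinct, and with probability $0$ otherwise.
By Lemma \ref{lem_embed}, and since $N\geq T^3$, the expected number of retained placements is at least
\begin{equation}\label{eq_first}
\lambda m\,(1-2T^2/N)\geq \tfrac{9}{10}\lambda m .
\end{equation}
We also record a crude bound. For two distinct placements to be retained, the first must be retained and the second must be marked. Hence
\begin{equation}\label{eq_crude}
\mathbb{P}(\text{both are retained}\mid\Sigma)\leq\rho\lambda/N .
\end{equation}

\subsection{Counting clashes}

A placement $(i,x)$ gives two oriented paths, one for each reading of $u_i$.
Say that two distinct retained placements \emph{clash} in either of the following cases:
\begin{enumerate}
\item they have the same index $i$;
\item they have different indices, and an oriented path of the first begins with the same oriented edge as an oriented path of the second.
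\end{enumerate}

\begin{lem}\label{lem_clash}
The expected number of clashing pairs is at most $13\lambda^2m$.
\end{lem}

\begin{proof}
We start with the first kind, and we condition on $\Sigma$.
If the placements $(i,x)$ and $(i,y)$ have no common vertex, then they are retained independently.
Such pairs contribute at most $\lambda^2m/2$.
For given $(i,x)$, there are at most $(T+1)^2\leq4T^2$ values of $y$ for which the two paths meet, because each prefix of $u_i$ acts as a permutation.
By \eqref{eq_crude}, these pairs contribute at most
$$\tfrac12\, mN\cdot4T^2\cdot\rho\lambda/N=2\lambda^2T^2\ell Q\leq2\lambda^2m .$$
So the first kind contributes at most $3\lambda^2m$.

For the second kind, fix readings $v,v'$ of two different members $u_i,u_j$ that have the same first letter, and fix $z\in V$.
The paths labelled $v$ and $v'$ that start at $z$ determine two placements. Every clash of the second kind arises in this way.
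Let $Y=[1,v]\cup[1,v']$. This tree has at most $2T$ edges.

By Lemma \ref{lem_embed}, the map $g\mapsto zg$ fails to be injective on $Y$ with probability at most $8T^2/N$.
Using \eqref{eq_crude} and summing over $v,v',z$, we see that this case contributes at most
$$2m^2N\cdot\frac{8T^2}{N}\cdot\frac{\rho\lambda}{N}=16\lambda^2T^2Q\leq\lambda^2m .$$

Now condition on a graph $\Sigma$ for which this map is injective.
Let $k\geq1$ be the length of the longest common prefix of $v$ and $v'$, and let $q$ be the probability that both placements are retained.
There are three possibilities.
\begin{itemize}
\item If one word is a proper prefix of the other, then $q=0$, since the last edge of the shorter one would have to be both cut and uncut.
\item If $v=v'$, then $q=\rho_i\rho_j\theta_i=\lambda^2/(N^2\theta_j)\leq\lambda^2\ell^2Q/N^2$.
\item Otherwise, the union of the two paths is a tripod with $|v|+|v'|-k$ edges. Its three extreme edges must be cut, and the others must be uncut. So
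$$q=\rho_i\rho_j\,\phi^3(1-\phi)^{|v|+|v'|-k-3}=\frac{\lambda^2\ell}{N^2}\,(1-\phi)^{1-k}.$$
The last factor is at most $4$ if $k<\ell$, and it is always at most $Q$.
\end{itemize}
In all cases, $q\leq\lambda^2\ell N^{-2}\big(4+Q\,\omega(v,v')\big)$.
Summing over $v,v',z$ gives at most
$$\frac{\lambda^2\ell}{N}\big(8m^2+Q\,\omega(\calU)\big)\leq9\lambda^2m .$$
The three contributions add up to $13\lambda^2m$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_pack}]
Discard one placement from each clashing pair.
By \eqref{eq_first} and Lemma \ref{lem_clash}, there is an outcome in which at least
$$\big(\tfrac9{10}\lambda-13\lambda^2\big)m\geq m/100$$
retained placements are left. No two of them clash.
In particular their indices are distinct, and they define a subfamily $\calV$ of $\calU$.

Open $\Sigma$ at the cuts as follows.
Replace each cut edge, going from $x$ to $y$ with label $a$, by an edge labelled $a$ from $x$ to a new leaf and an edge labelled $a$ from another new leaf to $y$.
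The new graph is folded, and every connection lifts to a path from a leaf to a leaf with the same label.

The leaf at which a lifted oriented path begins determines the first oriented edge of this path in $\Sigma$.
These oriented edges are distinct for the two orientations of one connection, because its vertices are distinct.
They are distinct for two different remaining connections, because there is no clash.
Hence the union of the lifts is a model of $\calV$. It has at most $N+2m\leq2m\ell$ vertices.
\end{proof}

\section{Application to laws}\label{sec_laws}

We now break a long word into pieces to which the two preceding sections apply.

\begin{prop}\label{prop_model}
Let $u$ be a reduced word of length $L\geq KQT^4$ whose two endpoints are aperiodic.
Then $\sigma(u)\leq410\,L/K$.
\end{prop}

\begin{proof}
Partition the vertices of $[1,u]$ into $B=\lceil(L+1)/T\rceil$ blocks, each made of at most $T$ consecutive vertices.
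Note that $L/T\leq B\leq2L/T$.
Call a block \emph{rich} if it contains at least $3\ell$ aperiodic vertices.

In each rich block, choose one vertex uniformly among the first $\ell$ aperiodic vertices, and one among the last $\ell$. All these choices are independent.
The subword between the two chosen vertices of a block is called a \emph{piece}. Its length lies in $(\ell,T]$.
Let $\calU=(u_1,\dots,u_m)$ be the family of pieces, so that $m\leq B$, and write
$$u=r_0u_1r_1\cdots u_mr_m .$$
If $r_0$ or $r_m$ is empty, we omit it.

The segments $r_j$ are disjoint and have aperiodic endpoints.
Together, they contain at most $3\ell$ aperiodic vertices of each block.
By Proposition \ref{prop_wind},
\begin{equation}\label{eq_rest}
\sum_j\sigma(r_j)\leq3\ell B+2L/K .
\end{equation}

We claim that the pieces can be chosen so that
\begin{equation}\label{eq_omega}
Q\,\omega(\calU)\leq(B/K)^2 .
\end{equation}
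Let $v,v'$ be readings of the pieces of two different rich blocks, and condition on $v$.
The reading $v'$ starts at a vertex that is uniform among $\ell$ aperiodic vertices of its block.
By Lemma \ref{lem_runs}(2), at most $T/P+1\leq2T/P$ of these are followed, in the direction of $v'$, by the first $\ell$ letters of $v$.
So $v$ and $v'$ have the same first $\ell$ letters with probability at most $2T/(P\ell)=2K/P$.
For $v'$ to be equal to $v$, its other endpoint must moreover take one prescribed value. So $v=v'$ with probability at most $2K/(P\ell)$.
It follows that $\omega(v,v')$ has expectation at most $4K/P$.
Thus $\omega(\calU)$ has expectation at most $8KB^2/P=B^2/(K^2Q)$, which proves the claim.

Fix pieces that satisfy \eqref{eq_omega}.
Since $B/K\geq L/(KT)\geq QT^3$, Proposition \ref{prop_pack} applies to every subfamily of $\calU$ with at least $B/K$ members.
Apply it repeatedly, and remove the subfamily that it provides each time, until fewer than $B/K$ pieces are left.
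Before the $j$-th application, where $j\geq 0$, there are at most $(99/100)^jB$ pieces.
So the models obtained have at most $200\,\ell B$ vertices in total.
Each of the pieces left at the end lies in a block, so it has a model with at most $T$ vertices. These add at most $TB/K=\ell B$ vertices.
Hence $\sigma(\calU)\leq201\,\ell B$.

By Lemma \ref{lem_glue} and \eqref{eq_rest}, we get $\sigma(u)\leq204\,\ell B+2L/K$.
We conclude by using $\ell B\leq2L/K$.
\end{proof}

By \eqref{eq_const}, we have $KQT^4=2^{16}K^{25}2^{10K}$.
For large $L$, let $K(L)$ be the largest integer $K$ for which this number is at most $L$. Then
\begin{equation}\label{eq_K}
K(L)\sim\tfrac1{10}\log_2L\qquad\text{as }L\to\infty .
\end{equation}

\begin{thm}\label{thm_main}
There are absolute constants $C,c>0$ such that every element $w$ of length $L\geq 2$ of a finitely generated free group satisfies
$$D(w)\leq C\,\frac{L}{\log L}.$$
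Every non-trivial law of $\Sym(n)$, in any number of letters, has length at least $c\,n\log n$.
\end{thm}

\begin{proof}
Since $D(w)\leq L+1$, we may assume that $L$ is large. Take $K=K(L)$.
Add a new letter $t$ to the alphabet, and consider the reduced word $u=twt\m$.

The label of a run has a period at most $P$ and has length at least $2P$. So its first letter occurs in it at least twice, and so does its last letter.
Each of the letters $t$ and $t\m$ occurs only once in $u$. Therefore both endpoints of $u$ are aperiodic.

By Proposition \ref{prop_model} and Lemma \ref{lem_hall}(1), $u$ acts non-trivially on a set of at most $410(L+2)/K$ points.
So does its conjugate $w$.
Restricting the action to the original free group, and using \eqref{eq_K}, we get
$$D(w)\leq5000\,L/\log_2L$$
for all $L$ larger than an absolute constant. This proves the first assertion.

If $w$ is a non-trivial law of $\Sym(n)$ with $n\geq2$, then $n<D(w)\leq L+1$, so $L\geq n$.
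Hence $n<CL/\log L\leq CL/\log n$, and the second assertion follows.
\end{proof}

\section{Primitive elements}\label{sec_prim}

\begin{thm}\label{thm_prim}
There is an absolute constant $C$ such that every element of length $L\geq 2$ of a finitely generated free group which is not a proper power is primitive in a subgroup of index at most $CL/\log L$.
\end{thm}

\begin{proof}
The conclusion is invariant under conjugation, and $L/\log L$ increases for $L\geq3$.
So we may assume that the element $w$ is cyclically reduced.
A circle labelled $w$ is then folded, and $w$ is primitive in a subgroup of index $L$ by Lemma \ref{lem_hall}(2).
We may therefore assume that $L$ is large. Take $K=K(L)$.

Let $\gamma$ be the axis of $w$.
Since $w$ is not a proper power, it generates the stabilizer of $\gamma$. As $L>P$, the axis $\gamma$ is not short.
Its runs are permuted by $w$. We distinguish two cases.

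Assume first that $\gamma$ has an aperiodic vertex.
After a cyclic permutation of $w$, we may assume that this vertex is $1$. Both endpoints of the word $w$ are then aperiodic.
Proposition \ref{prop_model} gives a model of $w$ with at most $410L/K$ vertices, and we may take it to be connected.
A path with reduced label cannot pass through a leaf, so the path labelled $w$ crosses its first edge $e$ only once.

Identify the two endpoints of this path.
Since $w$ is cyclically reduced, we obtain a folded graph $\Gamma$, in which $w$ labels a loop that crosses $e$ exactly once.
In particular $e$ does not separate, so some spanning tree avoids it.
In the corresponding basis of $\pi_1(\Gamma)$, the generator associated with $e$ occurs exactly once in $w$.
Thus $w$ is primitive in $\pi_1(\Gamma)$, and we conclude by Lemma \ref{lem_hall}(2) and \eqref{eq_K}.

Assume now that every vertex of $\gamma$ lies in a run.
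Let $R_1,\dots,R_k$ be the runs that start at a vertex of $[1,w]$ other than $w$.
Every run is equal to $w^jR_i$ for a unique pair $(i,j)$, and $\sum_i\Lambda_i\leq2L$ by Lemma \ref{lem_runs}(1).
Choose $h_1,\dots,h_k$ as in Section \ref{sec_circles}, and use $h_{i,j}=w^jh_iw^{-j}$ for the run $w^jR_i$.
By Lemma \ref{lem_pingpong}, the elements $h_{i,j}$ form a basis of the group $H$ that they generate.

We claim that $w,h_1,\dots,h_k$ is a basis of the group $G=\langle w,h_1,\dots,h_k\rangle$.
Any word in these elements can be rewritten as a word in the $h_{i,j}$ followed by a power $w^e$.
If it represents the identity, then $w^e\in H$, so conjugation by $w^e$ acts trivially on the abelianization of $H$.
This conjugation sends $h_{i,j}$ to $h_{i,j+e}$, so $e=0$.
The word in the $h_{i,j}$ is then freely trivial, and the claim follows.

The set $Z=[1,w]\cup A_1\cup\dots\cup A_k$ is connected, and it meets its image under each generator of $G$.
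So $GZ$ is a $G$-invariant subtree of $\calT$, and $G\backslash GZ$ is a connected folded graph with fundamental group $G$.
Every vertex of $Z$ is in the $G$-orbit of a vertex of some $A_i$.
Hence this graph has at most $\sum_ic_i\leq2L/K$ vertices.
By Lemma \ref{lem_hall}(2), $G$ is a free factor of a subgroup of index at most $2L/K$, and $w$ is primitive in that subgroup.
\end{proof}

\end{document}
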